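\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\dom}{\partial\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\divt}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[A criterion for the regularity problem]{The regularity problem for elliptic operators: a testing criterion and the failure of duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

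\begin{abstract}
Let $L=\divt A\nabla$ be a real elliptic operator with bounded measurable coefficients on a bounded chord-arc domain in $\R^n$, $n\ge3$. We prove that the regularity problem is solvable in $L^p$ if and only if the Dirichlet problem for $L^*$ is solvable in $L^{p'}$ and the $n$ coordinate functions pass a local test. The test cannot be omitted, even for continuous diagonal coefficients on a smooth domain. This answers a question of Dindo\v s and Kirsch. We also show that solvability of the regularity problem at any positive exponent, or merely a bound on big pieces of the boundary for Lipschitz data, implies solvability for some $p>1$.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives a necessary and sufficient condition for the solvability of the regularity problem for elliptic operators in divergence form. It also shows that solvability of the adjoint Dirichlet problem is not sufficient, even on a smooth domain.

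We consider $L=\divt A\nabla$ and $L^*=\divt A^T\nabla$, where $A$ is a real, bounded, measurable and uniformly elliptic matrix on a bounded domain $\Omega\subset\R^n$, $n\ge3$. Put $d=n-1$, $\sigma=\mathcal H^d|_{\dom}$ and $\delta(X)=\dist(X,\dom)$. For $Q\in\dom$ put
\[
\Delta_r(Q)=\dom\cap B_r(Q),\qquad T_r(Q)=\Omega\cap B_r(Q).
\]
We always assume that $\sigma(\Delta_r(Q))\approx r^d$ for $r<\diam\Omega$ and that $\Omega$ is \emph{uniform}: any $X,Y\in\Omega$ are joined by a curve in $\Omega$ of length at most $C|X-Y|$ on which $\delta(Z)\ge c\min(|Z-X|,|Z-Y|)$. If each such ball $B_r(Q)$ also contains a ball of radius $cr$ disjoint from $\Omega$, then $\Omega$ is \emph{chord-arc}. Lipschitz domains are chord-arc. For $f\in C(\dom)$, the solution of $Lu=0$ with boundary values $f$ is denoted by $u_f$.

On Lipschitz domains, Kenig and Pipher \cite{KP} proved that solvability of the $L^p$ regularity problem, $(R)_p$, implies solvability of the $L^{p'}$ Dirichlet problem for $L^*$, $(D^*)_{p'}$. Shen \cite{She} proved the converse provided $(R)_q$ holds for some $q>1$. Dindo\v s and Kirsch \cite{DK} reduced this proviso to solvability in the Hardy--Sobolev space $HS^1$, and asked whether it can be dropped. Gallegos, Mourgoglou and Tolsa \cite{GMT} extended the extrapolation from this endpoint to corkscrew domains with Ahlfors regular boundary. They also showed that $(R)_p$ implies $(R)_q$ for $q$ slightly below $1$.

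No proviso is needed for the Laplacian \cite{MT}, for transversally independent coefficients \cite{HKMP}, or under a Carleson condition on the coefficients \cite{DHP,MPT}. On the other hand, Gallegos \cite{Gal} showed that the converse fails on the complement of the four-corner Cantor set, using the operator of David and Mayboroda \cite{DM}. There the obstruction is the unrectifiable boundary. As far as we know, the question has remained open on Lipschitz domains; see \cite{Din} for a recent parabolic version of Shen's theorem.

We need the following definitions to state our results.

\begin{definition}
Fix a large $\kappa=\kappa(\Omega)$, let $\Gamma(P)=\{X\in\Omega:|X-P|<\kappa\delta(X)\}$, and put
\[
N(h)(P)=\sup_{X\in\Gamma(P)}\Big(\fint_{B_{\delta(X)/2}(X)}|h|^2\Big)^{1/2}.
\]
We write $N_r$ when the supremum is restricted to $|X-P|<r$. For $0<p<\infty$ we say that $(R)_p$ holds if
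\[
\|N(\nabla u_f)\|_{L^p(\sigma)}\le C\|g\|_{L^p(\sigma)}
\]
for every Lipschitz $f$ and every Haj\l asz gradient $g$ of $f$. The latter means that $g\ge0$ and $|f(P)-f(Q)|\le|P-Q|(g(P)+g(Q))$ for $P,Q$ outside a null set. For $1<p<\infty$ we say that $(D^*)_{p'}$ holds if every solution $u\in C(\overline\Omega)$ of $L^*u=0$ satisfies $\|\sup_{\Gamma(\cdot)}|u|\|_{L^{p'}(\sigma)}\le C\|u\|_{L^{p'}(\sigma)}$.
\end{definition}

On a Lipschitz domain the Haj\l asz spaces are the Sobolev spaces $H^{1,p}$ for $p>1$ and $HS^1$ for $p=1$; see \cite{BD,GMT}. So, apart from lower order terms, $(R)_p$ and $(R)_1$ are the conditions $(R)_p$ and $(R)_{HS^1}$ of \cite{DK}. Let $\omega$ be the elliptic measure of $L^*$ with a fixed pole. Then $(D^*)_{p'}$ holds exactly when $\omega$ lies in the reverse H\"older class $RH_p$ with respect to $\sigma$, and $A_\infty=\bigcup_{p>1}RH_p$; see \cite{Ken,MPT}.

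\begin{definition}
A Lipschitz function $f$ on $\dom$ is \emph{admissible} if there are $M,\eta>0$ with the following property. For all $Q\in\dom$ and $0<r<\diam\Omega$ there is a solution of $Lh=0$ in $T_r(Q)$, continuously equal to $f$ on $\Delta_r(Q)$, such that $|h-f(Q)|\le Mr$ and
\[
\sigma\big(\{P\in\Delta_{r/2}(Q):N_{r/4}(\nabla h)(P)\le M\}\big)\ge\eta r^d .
\]
We say that $(R)_0$ holds if every Lipschitz function is admissible, with constants that may depend on the function. We say that $(T)$ holds if the coordinate functions $X_1,\dots,X_n$ are admissible.
\end{definition}

Our main results are the following three theorems.

\begin{theorem}\label{A}
The following are equivalent:
\begin{itemize}
\item $(R)_0$ holds;
\item $(R)_q$ holds for some $0<q<\infty$;
\item $(R)_1$ holds;
\item $(R)_p$ holds for some $1<p<\infty$.
\end{itemize}
In that case $\omega\in A_\infty$, and for each $1<p<\infty$ the conditions $(R)_p$ and $(D^*)_{p'}$ are equivalent.
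\end{theorem}

\begin{theorem}\label{B}
Let $\Omega$ be chord-arc and $1<p<\infty$. Then
\begin{align*}
(R)_p&\iff (D^*)_{p'}\text{ and }(T),\\
(R)_1&\iff \omega\in A_\infty\text{ and }(T).
\end{align*}
\end{theorem}

\begin{theorem}\label{C}
Let $\mu$ be a concave modulus of continuity with $\int_0^1\mu(s)^2\,\frac{ds}s=\infty$. There are a bounded $C^\infty$ domain $\Omega$ and a diagonal elliptic matrix $A$, smooth in $\Omega$, equal to the identity on $\dom$ and satisfying $|A(X)-A(Y)|\le\mu(|X-Y|)$, such that
\begin{itemize}
\item $d\omega/d\sigma\approx1$, so $(D^*)_{p'}$ holds for all $1<p<\infty$;
\item $(T)$ fails, so $(R)_q$ fails for all $0\le q<\infty$.
\end{itemize}
\end{theorem}

Theorem \ref{A} lowers the exponent $1$ in the main theorem of \cite{DK} to $0$. In uniform domains it also gives the converse of the extrapolation below $1$ in \cite{GMT}. Theorem \ref{B} identifies what must be added to $(D^*)_{p'}$: one condition, independent of $p$, on $n$ functions. The condition on $\mu$ in Theorem \ref{C} is sharp, since on a smooth domain a square Dini modulus gives $(R)_p$ for all $1<p<\infty$ by \cite{DPR}.

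Two comments concern the geometric hypotheses. It is reported in \cite{Mer} that $(R)_1$ for any $L$ forces $\dom$ to be uniformly rectifiable, and a uniform domain with such a boundary is chord-arc \cite{AHMNT}. By that result, which we do not use, the chord-arc hypothesis in Theorem \ref{B} excludes no uniform domain on which the problem is solvable. We do not treat domains that fail to be uniform. Some connectivity is needed in Theorem \ref{A}: for the Laplacian, a weak type $(1,1)$ regularity estimate holds in all bounded corkscrew domains with uniformly rectifiable boundary \cite{Gal}, although harmonic measure may then fail to be absolutely continuous \cite{BJ}.

Several of our tools are borrowed. Theorem \ref{B} is modelled on the $T(1)$ theorem \cite{DJo} and its local versions \cite{Chr}. Its proof combines duality with a Poisson problem, as in \cite{DHP,MPT}, with correctors as in homogenization \cite{AL}. The randomization in the proof of Theorem \ref{A} is in the spirit of \cite{Ste}, and sums of boundary bumps over many scales appear in \cite{Gal}. Lemma \ref{JN} is a John--Str\"omberg argument \cite{Str}.

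\section{Dyadic Cubes and Estimates for Solutions}

Implicit constants may depend on $\Omega$, on $L$ and on parameters already fixed, but never on the cubes or balls involved.

By \cite{Chr,HK} there are Borel partitions $\D_k$, $k\ge k_0$, of $\dom$, each refining the previous one, such that every cube $I\in\D_k$ satisfies
\[
\Delta_{c\ell(I)}(Q_I)\subset I,\qquad \diam I\le\ell(I):=2^{-k}
\]
for some point $Q_I$. We take $k_0$ large and regard cubes of different generations as distinct. The family $\D(J)$ consists of $J$ and its descendants. Put $T_I=T_{4\ell(I)}(Q_I)$, and fix a ball $B_I\subset T_{2\ell(I)}(Q_I)$ whose radius and distance to $\dom$ are comparable to $\ell(I)$. The balls $B_I$ have bounded overlap.

Let $B_*$ be a ball with $4B_*\subset\Omega$, centred at the pole of $\omega$. Define the averaged Green function $G\in W^{1,2}_0(\Omega)$ by
\[
\int A\nabla G\cdot\nabla\phi=\fint_{B_*}\phi,\qquad\phi\in W_0^{1,2}(\Omega).
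\]
It is positive and bounded. Write $\theta(S)=\omega(S)/\sigma(S)$ and
\[
\theta_J^*(P)=\sup\{\theta(I):P\in I\in\D(J)\}.
\]

We use the following standard facts, with some $\alpha>0$; see \cite{CFMS,Ken}, and \cite{AHMT,DFM} for the present generality. Here $\Delta=\Delta_r(Q)$ is a small surface ball, and $X$ is called a corkscrew point if $|X-Q|\lesssim r\lesssim\delta(X)$.
\begin{itemize}
\item[(F1)] The measure $\omega$ is doubling, $G\lesssim r\theta(\Delta)$ in $T_{4r}(Q)$, and $G\approx r\theta(\Delta)$ at corkscrew points.
\item[(F2)] The elliptic measures of $\Delta$ for $L$ and $L^*$ are $\gtrsim1$ at corkscrew points. If $|f|\le\chi_\Delta$, then $|u_f(X)|\lesssim(r/|X-Q|)^{n-2+\alpha}$.
\item[(F3)] Let $Lz=0$ and $|z|\le r\theta(\Delta)$ in $T_{4r}(Q)$, and let $z$ vanish on $\Delta_{4r}(Q)$. Then $|z|\lesssim G$ in $T_{3r}(Q)$, and $\osc_{T_s(P)}(z/G)\lesssim(s/r)^\alpha$ for $P\in\dom$, $|P-Q|\le r$, $s\le2r$. If $z$ is a positive solution in $\Omega$ vanishing on $\Delta_{4r}(Q)$, then $z/G$ is comparable in $T_{3r}(Q)$ to its value at a corkscrew point.
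\end{itemize}
If $\omega\in RH_s$, the maximal theorem gives
\begin{equation}\label{RH}
\fint_J(\theta_J^*)^s\,d\sigma\lesssim\theta(J)^s .
\end{equation}
If $\omega\in A_\infty$ and $\varepsilon>0$, there is $\Theta$ such that, for all $P\in J$ outside a set of measure $\varepsilon\sigma(J)$,
\begin{equation}\label{two}
\Theta^{-1}\le\theta(I)/\theta(J)\le\Theta\quad\text{whenever }P\in I\in\D(J).
\end{equation}
Indeed, the upper bound fails on a set of $\sigma$-measure at most $\sigma(J)/\Theta$, and the lower bound on a set of $\omega$-measure at most $\omega(J)/\Theta$.

We measure solutions by
\begin{gather*}
\lambda_I(u)=\frac1{\ell(I)}\Big(\fint_{B_I}u-u(Q_I)\Big),\qquad
\beta_I(u)=\frac1{\ell(I)}\osc_{T_I}u,\\
\M_Ju(P)=\sup_{P\in I\in\D(J)}\beta_I(u).
\end{gather*}
Note that $|\lambda_I|\le\beta_I\le2\beta_{I'}$ when $I'$ is the parent of $I$. By Caccioppoli's inequality,
\begin{equation}\label{NM}
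N_{\ell(J)}(\nabla u)\lesssim\M_Ju\quad\text{on }J.
\end{equation}

\begin{lemma}\label{van}
Let $z\in C(\overline\Omega)$ be a solution which is constant on $\Delta_{4\ell(J)}(Q_J)$, and let $I\in\D(J)$. Then
\begin{align}
\beta_I(z)&\lesssim\beta_J(z)\,\frac{\theta(I)}{\theta(J)},\label{vana}\\
\beta_I(z)&\lesssim|\lambda_I(z)|+\Big(\frac{\ell(I)}{\ell(J)}\Big)^\alpha\beta_J(z)\,\frac{\theta(I)}{\theta(J)}.\label{vanb}
\end{align}
\end{lemma}

\begin{proof}
We may assume that the constant is $0$ and that $I\ne J$. Then \eqref{vana} follows from (F1) and (F3). The number $a=\int_{B_I}z\big/\int_{B_I}G$ is a weighted mean of $z/G$ over $B_I$. So in $T_I$ we have
\[
|z|\le|a|G+G\osc_{T_I}(z/G),
\]
and $|a|G\lesssim\ell(I)|\lambda_I(z)|$ by (F1). Now (F3) gives \eqref{vanb}.
\end{proof}

Fix $\Lambda>1$ such that $\dom$ meets every small annulus $\{r\le|X-Q|\le\Lambda r\}$ with $Q\in\dom$. For a cube $J$ let $U_J=B_{10\Lambda\ell(J)}(Q_J)$. Let $\varphi_J$ be a standard cutoff, equal to $1$ on $U_J$ and supported in $2U_J$. Choose $Q_J'\in\dom\setminus U_J$ with $|Q'_J-Q_J|\lesssim\ell(J)$, and set
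\[
u_f^J=u_{\varphi_J(f-f(Q_J'))}.
\]
This solution is linear in $f$ and satisfies $|u_f^J|\lesssim\ell(J)\Lip f$. It equals $u_f$ if $f$ vanishes outside $U_J$. Define
\[
\mathcal Y_m(f,J)=\{P\in J:|\lambda_I(u_f^J)|\le m\text{ whenever }P\in I\in\D(J)\}.
\]
Let $\A_m$ be the set of Lipschitz $f$ with $\sigma(\mathcal Y_m(f,J))\ge\sigma(J)/m$ for all cubes $J$. Our proofs pass through the following condition:
\begin{itemize}
\item[$(B)$] there are $m$, $f_0$ and $\tau>0$ such that $f_0+\tau f\in\A_m$ whenever $\Lip f\le1$.
\end{itemize}

\begin{lemma}\label{adm}
Every admissible function lies in some $\A_m$. Moreover, for $0<q<\infty$, $(R)_q$ implies $(R)_0$, and $(R)_0$ implies $(B)$.
\end{lemma}

\begin{proof}
Let $f$ be admissible with constants $M\ge\Lip f$ and $\eta$. Given $J$, choose $r\approx\ell(J)$ with $\Delta_r(Q_J)\subset J$, and let $h$ be the corresponding solution in $T_r(Q_J)$. Suppose that $P\in\Delta_{r/2}(Q_J)$, $N_{r/4}(\nabla h)(P)\le M$, $P\in I$ and $\ell(I)\le cr$.

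Since $\kappa$ is large, the balls $B_{I'}$ with $P\in I'\in\D(I)$ are linked by Harnack chains with centres in $\Gamma(P)\cap B_{r/4}(P)$. Poincar\'e's inequality and telescoping give $|\lambda_I(h)|\lesssim M$. The function $z=u_f^J+f(Q'_J)-h$ vanishes on $\Delta_r(Q_J)$ and is $O(Mr)$. So (F1) and (F3) give $|\lambda_I(z)|\lesssim M\theta(I)/\theta(J)$. For larger $I\in\D(J)$ we have $|\lambda_I(u_f^J)|\lesssim M$ trivially. Since $\sigma(\{\theta^*_J>\Theta\theta(J)\})\le\sigma(J)/\Theta$, taking $\Theta$ large in terms of $\eta$ shows that $f\in\A_m$ for some $m$.

Assume $(R)_q$. Let $\varphi$ be a cutoff equal to $1$ on $B_r(Q)$ and supported in $B_{2r}(Q)$. Then $\varphi(f-f(Q))$ has the Haj\l asz gradient $C(\Lip f)\chi_{\Delta_{2r}(Q)}$. By Chebyshev's inequality, the solutions $h=f(Q)+u_{\varphi(f-f(Q))}$ show that $f$ is admissible.

Finally, each $\A_m$ is closed in the Banach space of Lipschitz functions modulo constants. Indeed, if $f_k\to f$, then $\limsup_k\mathcal Y_m(f_k,J)\subset\mathcal Y_m(f,J)$. Under $(R)_0$ these sets cover the space, and Baire's theorem gives $(B)$.
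\end{proof}

We next set up a duality argument that will be used twice. Let $J$ be a cube, $r=\ell(J)$, and let $E\subset\overline J$ be compact. Let $\cS\subset\D(J)$ be a finite nonempty family of disjoint cubes, each meeting $E$. Given a choice of signs, put
\[
\varepsilon=\min_{I\in\cS}\ell(I),\qquad D(X)=\varepsilon+\dist(X,E),\qquad
H=\sum_{I\in\cS}\pm\frac{\sigma(I)}{\ell(I)|B_I|}\chi_{B_I}.
\]
Then $|H|\lesssim D^{-2}$ and $\int|H|D\lesssim r^d$. Define $v\in W_0^{1,2}(\Omega)$ by
\begin{equation}\label{v}
\int A\nabla\phi\cdot\nabla v=\int H\phi,\qquad\phi\in W^{1,2}_0(\Omega).
\end{equation}
If $F$ is Lipschitz on $\R^n$ and $f=F|_{\dom}$, the choice $\phi=u_f-F$ gives
\begin{equation}\label{dual}
\sum_{I\in\cS}\pm\sigma(I)\lambda_I(u_f)=-\int_\Omega A\nabla F\cdot\nabla v+O(r^d\Lip F).
\end{equation}

\begin{lemma}\label{pot}
We have $|v|\lesssim1$ and $\int G|\nabla v|^2\lesssim\omega(J)$. Moreover, let $\Sigma$ be $\dom$ or a Lipschitz graph, and let $U\subset\Omega\cap2U_J$ be measurable. Suppose that for each $X\in U$ there is $P\in\Sigma$ with $|X-P|\lesssim D(X)\lesssim D(P)$. Then $\int_U|\nabla v|\lesssim r^d$.
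\end{lemma}

\begin{proof}
Write $v=\sum\pm v_I$ according to the terms of $H$. The Green function is at most $C|X-Y|^{2-n}$, so $0\le v_I\lesssim1$. By (F2) and the maximum principle outside $B_I$, we get $v_I(X)\lesssim\omega^X(I)$, where $\omega^X$ is the elliptic measure of $L^*$ with pole $X$. The cubes are disjoint, so $|v|\lesssim1$.

Take $\phi=Gv$ in \eqref{v}. Since $2\int vA\nabla G\cdot\nabla v=\fint_{B_*}v^2\ge0$, (F1) gives
\[
\int G|\nabla v|^2\lesssim\int|H|G\lesssim\sum_{I\in\cS}\omega(I)\le\omega(J).
\]

Cover $U$ by balls $B_i$ with centres $Z_i\in U$ and radii $D(Z_i)/4$, such that the balls $\frac15B_i$ are disjoint. Caccioppoli's inequality and the bounds on $v$ and $H$ give $\int_{B_i\cap\Omega}|\nabla v|\lesssim D(Z_i)^d$. Let $P_i\in\Sigma$ correspond to $Z_i$. On $B_{D(P_i)/2}(P_i)$ we have $D\approx D(Z_i)$, so these balls have bounded overlap. Hence
\[
\sum_iD(Z_i)^d\lesssim\mathcal H^d(\Sigma\cap B_{Cr}(Q_J))\lesssim r^d.\qedhere
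\]
\end{proof}

\begin{corollary}\label{marc}
If $f\in C(\dom)$ vanishes outside $U_J$ and $|f|\le\dist(\cdot,E)$, then $\sum_{I\in\cS}\sigma(I)|\lambda_I(u_f)|\lesssim\sigma(J)$.
\end{corollary}

\begin{proof}
Let $F=\varphi_J(\dist(\cdot,E)-2\delta)_+$ and $f^*=F|_{\dom}$. Then $|f|\le f^*$, so $|\lambda_I(u_f)|\le\lambda_I(u_{f^*})+2$ for $I\in\cS$. Apply \eqref{dual} with all signs positive. In $\Omega$, the bounded field $\nabla F$ vanishes a.e.\ outside $U=\Omega\cap2U_J\cap\{2\delta<\dist(\cdot,E)\}$. Lemma \ref{pot} applies to $U$, with $P$ a nearest boundary point.
\end{proof}

\section{The Regularity Problem for Lipschitz boundary data}

\subsection{$(R)_0$ implies $\omega\in A_\infty$}

The idea is as follows. If $\omega\notin A_\infty$, then near most points of some cube the density $\theta$ grows by a large factor $K$ between two scales. Such growth can be detected using about $K$ layers of bumps. With random coefficients, their sum has a gradient of size only about $\sqrt K$.

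\begin{theorem}\label{Ainf}
Condition $(B)$ implies $\omega\in A_\infty$.
\end{theorem}

\begin{proof}
Fix a cube $I_0$. Let $K$ be a large number, to be chosen independently of $I_0$. Implicit constants do not depend on $K$ until the last step.

\emph{Step 1: stopping cubes.} For a cube $J$, consider the maximal $I\in\D(J)$ with $\theta(I)>K\theta(J)$ or $\theta(I)<\theta(J)/2$. Call them \emph{high} and \emph{low} respectively, and let $Z_J$ be the part of $J$ which they do not cover. High cubes have $\theta(I)\lesssim K\theta(J)$. Covering $Z_J$ by cubes and using outer regularity gives $\omega(Z_J)\le K\theta(J)\sigma(Z_J)$. So, if $J_{\rm low}$ is the union of the low cubes,
\[
\omega(J)\le\tfrac12\omega(J)+CK\theta(J)\,\sigma(J\setminus J_{\rm low}).
\]
Thus $\sigma(J_{\rm low})\le(1-c/K)\sigma(J)$. Let $\J_0=\{I_0\}$, let $\J_{k+1}$ consist of the low cubes of the members of $\J_k$, and let $\J=\bigcup_k\J_k$. Then
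\begin{equation}\label{pack}
\sum_{J\in\J_k}\sigma(J)\le(1-c/K)^k\sigma(I_0),\qquad\sum_{J\in\J}\sigma(J)\lesssim K\sigma(I_0).
\end{equation}
The high cubes of the members of $\J$ are disjoint. Let $\cS$ be any finite family of them. For $I\in\cS$ let $J(I)\in\J$ be the cube for which $I$ is high. We claim that, for $K$ large,
\begin{equation}\label{claim}
\sigma\big({\textstyle\bigcup}\cS\big)\le\Big(1-\frac1{2m}\Big)\sigma(I_0).
\end{equation}

\emph{Step 2: random data.} Fix a smooth $\psi\ge0$, supported in $\{4<|X|<8\Lambda\}$ and equal to $1$ on $\{5\le|X|\le7\Lambda\}$. Put $\psi_J(X)=\ell(J)\psi((X-Q_J)/\ell(J))$. By (F2), $u_{\psi_J}\gtrsim\ell(J)$ on $B_J$. So (F1) and (F3) give
\begin{equation}\label{lower}
\lambda_I(u_{\psi_J})\gtrsim\theta(I)/\theta(J),\qquad I\in\D(J).
\end{equation}
Let $\xi_J$ be independent and uniformly distributed on $[-1,1]$. With $J$ running over $\{J(I):I\in\cS\}$, define
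\begin{gather*}
f=K^{-2/3}\sum_J\xi_J\psi_J,\\
E=\Big\{P\in\overline{I_0}:\sup_{s>0}\Big|K^{-2/3}\sum_{\ell(J)\ge s}\xi_J\nabla\psi_J(P)\Big|\le1\Big\}.
\end{gather*}
The set $E$ is compact, and $f$ vanishes outside $U_{I_0}$. Kolmogorov's maximal inequality and \eqref{pack} give
\[
\mathbb E\,\sigma(I_0\setminus E)\le K^{-4/3}\sum_J\int|\nabla\psi_J|^2\,d\sigma\lesssim K^{-1/3}\sigma(I_0).
\]
If $P\in E$, then
\begin{equation}\label{ptlip}
|f(X)-f(P)|\le C_1|X-P|\quad\text{for all }X,
\end{equation}
with $C_1$ depending only on $\Omega$. To see this, put $s=|X-P|$ and note that the supports of the $\psi_J$ in one generation have bounded overlap. The terms with $\ell(J)<s$ therefore contribute $O(s)$. By Taylor's formula, the others contribute at most $s+Cs^2\sum_{2^{-k}\ge s}2^k\lesssim s$.

Let $\tau'=\tau/C_1$ and $w=u_{f_0}^{I_0}+\tau'u_f$. For $I\in\cS$, the number $\lambda_I(w)$ is an affine function of $\xi_{J(I)}$. By \eqref{lower} its slope is $\gtrsim K^{1/3}$. So $I$ belongs to
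\[
\cS'=\{I\in\cS:|\lambda_I(w)|\le K^{1/6}\}
\]
with probability $\lesssim K^{-1/6}$. We can therefore fix the $\xi_J$ so that
\begin{equation}\label{small}
\sigma(I_0\setminus E)+\sigma\big({\textstyle\bigcup}\cS'\big)\lesssim K^{-1/6}\sigma(I_0).
\end{equation}

\emph{Step 3: proof of the claim.} By \eqref{ptlip} there is a $C_1$-Lipschitz function $\tilde f$ which equals $f$ on $E$ and vanishes outside $U_{I_0}$. It satisfies $|f-\tilde f|\le2C_1\dist(\cdot,E)$. By $(B)$, the set $\mathcal Y=\mathcal Y_m(f_0+\tau'\tilde f,I_0)$ has measure at least $\sigma(I_0)/m$. Also
\[
u^{I_0}_{f_0+\tau'\tilde f}=w-\tau'u_{f-\tilde f}.
\]
So if $I\in\cS\setminus\cS'$ meets $\mathcal Y\cap E$, then $\tau'|\lambda_I(u_{f-\tilde f})|\ge K^{1/6}-m$. For large $K$, Corollary \ref{marc} shows that these cubes have total measure $\lesssim K^{-1/6}\sigma(I_0)$. Together with \eqref{small} this gives $\sigma(\mathcal Y\cap\bigcup\cS)\lesssim K^{-1/6}\sigma(I_0)$, and \eqref{claim} follows.

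\emph{Step 4: conclusion.} Fix such a $K$, and choose $k_1$ with $(1-c/K)^{k_1}\le1/(4m)$. By \eqref{pack} and \eqref{claim}, the set
\[
Z=\bigcup_{k<k_1}\bigcup_{J\in\J_k}Z_J
\]
has measure at least $\sigma(I_0)/(4m)$. By doubling, a low cube $I$ of $J$ has $\theta(I)\gtrsim\theta(J)$. So every $I\in\D(I_0)$ meeting $Z$ has $\theta(I)\ge c^{k_1}\theta(I_0)$. By outer regularity, $\omega(S)\gtrsim\theta(I_0)\sigma(S\cap Z)$ for Borel sets $S\subset I_0$. Hence
\[
\sigma(S)\ge\Big(1-\frac1{8m}\Big)\sigma(I_0)\quad\Longrightarrow\quad\omega(S)\gtrsim\omega(I_0).
\]
This holds for every cube $I_0$. For a doubling measure it is one of the standard characterizations of $A_\infty$ \cite{CF}.
\end{proof}

\subsection{$(R)_0$ implies $(R)_1$ and $(R)_p$}

We first pass from big pieces to an integral estimate.

\begin{lemma}\label{JN}
Let $\omega\in RH_s$ with $s>1$, and let $f\in\A_m$ with $\Lip f\le m$. Then $\fint_J(\M_Ju_f^J)^s\,d\sigma\le C$ for all cubes $J$, where $C$ depends only on $m$, $s$, $L$ and $\Omega$.
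\end{lemma}

\begin{proof}
Fix $J$ and put $u=u_f^J$. For suitable $\Theta$, condition \eqref{two} holds on a set $\mathcal Y\subset\mathcal Y_m(f,J)$ of measure at least $\sigma(J)/(2m)$. Let $P\in\mathcal Y$, let $J=I_0\supset I_1\supset\cdots$ be the cubes containing $P$, and put $b_k=\beta_{I_k}(u)$.

For $k\ge j$, apply \eqref{vanb} to $z=u-u_f^{I_{k-j}}$ and the cubes $I_k\subset I_{k-j}$. Since $|\lambda_{I_k}(u)|\le m$ and $\beta_{I_k}(u_f^{I_{k-j}})\lesssim2^jm$, we get
\[
b_k\le C2^jm+C2^{-j\alpha}\Theta^2(b_{k-j}+m).
\]
Fix $j$ with $C2^{-j\alpha}\Theta^2\le1/2$. For $k<j$ we have $b_k\lesssim2^jm$. It follows that $\M_Ju\le M_1$ on $\mathcal Y$, with $M_1$ independent of $J$.

Let $\mathcal F$ be the family of maximal $I\in\D(J)$ with $\beta_I(u)>M_1$. These cubes miss $\mathcal Y$, differ from $J$, and satisfy $\beta_I(u)\le2M_1$. Let $\M^k_J$ be defined like $\M_J$, using only cubes at most $k$ generations below $J$. Applying \eqref{vana} to $u-u_f^I$ gives, on $J$,
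\[
\M_J^ku\le M_1+\sum_{I\in\mathcal F}\chi_I\Big(\M_I^{k-1}u_f^I+C\frac{\theta_I^*}{\theta(I)}\Big).
\]
By \eqref{RH}, the finite numbers $a_k=\sup_J(\fint_J(\M_J^ku_f^J)^s\,d\sigma)^{1/s}$ satisfy
\[
a_0\le C,\qquad a_k\le C+\Big(1-\frac1{2m}\Big)^{1/s}a_{k-1}.
\]
So they are bounded, and we let $k\to\infty$.
\end{proof}

\begin{theorem}\label{Rp}
Assume $(B)$. Then $(R)_1$ holds, and $(R)_p$ holds for every $1<p<\infty$ with $\omega\in RH_p$.
\end{theorem}

\begin{proof}
By Theorem \ref{Ainf} and Gehring's lemma, in both cases $\omega\in RH_s$ for some $s>p$. Enlarge $m$ if necessary and apply Lemma \ref{JN} to $f_0$ and to $f_0+\tau f$. By subadditivity,
\begin{equation}\label{unif}
\fint_J(\M_Ju_f^J)^s\,d\sigma\lesssim1\quad\text{whenever }\Lip f\le1 .
\end{equation}

Call $a$ an atom for $\Delta=\Delta_r(Q)$, $r\le2\diam\Omega$, if $\Lip a\le1$ and $|a|\le r\chi_\Delta$. Put $S_0=2\Delta$ and $S_k=2^{k+1}\Delta\setminus2^k\Delta$ for $k\ge1$. We claim that
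\begin{equation}\label{mol}
\int_{S_k}N(\nabla u_a)^s\,d\sigma\lesssim2^{-k(d+\alpha)s}(2^kr)^d.
\end{equation}
Cover $S_k$ by boundedly many cubes $J$ which meet it and have $2^kr\lesssim\ell(J)\le2^kr/20$. For $P\in J$, the points of $\Gamma(P)$ outside $B_{\ell(J)}(P)$ contribute $\lesssim2^{-k(d+\alpha)}$ to $N(\nabla u_a)(P)$, by (F2) and Caccioppoli's inequality. By \eqref{NM}, the others contribute $\lesssim\M_Ju_a(P)$. If $k\ge1$, then (F2) and \eqref{vana} give
\[
\M_Ju_a\lesssim2^{-k(d+\alpha)}\theta^*_J/\theta(J).
\]
If $k=0$, then \eqref{vana} for $u_a-u_a^J$ gives
\[
\M_Ju_a\lesssim\M_Ju_a^J+\theta_J^*/\theta(J).
\]
So \eqref{mol} follows from \eqref{RH} and \eqref{unif}.

For $\phi\ge0$ let $\phi^*$ be the supremum of the $L^{s'}$ averages of $\phi$ over surface balls containing the point. By \eqref{mol} and H\"older's inequality,
\begin{equation}\label{atom}
\int N(\nabla u_a)\phi\,d\sigma\lesssim\int_\Delta\phi^*\,d\sigma .
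\end{equation}

Now let $f$ be a nonconstant Lipschitz function with Haj\l asz gradient $g$. We may assume $g\le\Lip f$. Let $k_1$ be the least integer with $2^{k_1}\ge\fint g\,d\sigma$. For $k\ge k_1$ let $E_k$ be the closure of $\{g\le2^k\}$, after the exceptional null set is removed. Let $f_k$ be a $2^{k+1}$-Lipschitz extension of $f|_{E_k}$. Then $f_k=f$ for large $k$.

Up to an additive constant, $f_{k_1}$ is $C2^{k_1}$ times an atom for $\dom$. The function $f_{k+1}-f_k$ is $6\cdot2^k$-Lipschitz and vanishes on $E_k$. A Whitney partition of unity writes it as $C2^k$ times a uniformly convergent sum of atoms, whose balls lie in $\dom\setminus E_k$ and have bounded overlap. Since $g>2^k$ a.e.\ outside $E_k$, \eqref{atom} gives
\[
\int N(\nabla u_f)\phi\,d\sigma\lesssim2^{k_1}\int\phi^*\,d\sigma+\sum_k2^k\int_{\{g>2^k\}}\phi^*\,d\sigma\lesssim\|g\|_p\|\phi^*\|_{p'}.
\]
As $s'<p'\le\infty$, we have $\|\phi^*\|_{p'}\lesssim\|\phi\|_{p'}$, and $(R)_p$ follows.
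\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{adm}, each of the four conditions implies $(R)_0$ and $(B)$. By Theorems \ref{Ainf} and \ref{Rp}, $(B)$ implies $\omega\in A_\infty$, $(R)_1$, and $(R)_p$ whenever $(D^*)_{p'}$ holds. This includes all $p>1$ close to $1$. The implication from $(R)_p$ to $(D^*)_{p'}$ is known; see \cite{KP} and \cite[Theorem A.2]{MT}.
\end{proof}

\subsection{$A_\infty$ and $(T)$ imply $(R)_1$}

\begin{theorem}\label{T1}
Let $\Omega$ be chord-arc, and assume $\omega\in A_\infty$ and $(T)$. Then there is $m$ such that $f\in\A_m$ whenever $\Lip f\le1$.
\end{theorem}

\begin{proof}
Fix $f$ with $\Lip f\le1$ and a cube $J$, and put $r=\ell(J)$.

\emph{Step 1: coordinates and correctors.} By the theorem of David and Jerison \cite{DJ}, $T_{cr}(Q_J)$ contains a Lipschitz domain, of uniformly controlled character at scale $r$, whose boundary shares a set of measure $\gtrsim r^d$ with $J$. Choose a small chart of this domain that contains a fixed portion of that set. We obtain Cartesian coordinates $(x,y)\in\R^d\times\R$, a Lipschitz function $y_0$ on $\R^d$, and $r_1\approx r$ such that, with $t=y-y_0(x)$,
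\begin{gather*}
\mathcal Z=\{|x|<20nr_1,\ 0<t<20nr_1\}\subset T_r(Q_J),\\
\sigma(J\cap\{|x|\le r_1,\ t=0\})\gtrsim r^d.
\end{gather*}
From now on we use the variables $(x,t)$. The change is bi-Lipschitz and preserves volume. It turns $L$ into an operator of the same type, whose matrix we still call $A$.

For $1\le j\le d$ let $h_j=u_{x_j}^J$. Since $x_j$ is an affine function of $X$, $h_j$ is a linear combination of the $u^J_{X_i}$. By $(T)$, Lemmas \ref{adm} and \ref{JN}, and \eqref{two}, there is a compact set $E\subset J\cap\{|x|\le r_1,t=0\}$ with $\sigma(E)\gtrsim r^d$ such that
\begin{equation}\label{good}
\M_Jh_j\lesssim1\text{ on }E,\qquad\theta(I)\gtrsim\theta(J)\text{ for all }I\in\D(J)\text{ meeting }E.
\end{equation}
Put $w_j=h_j-\varphi_J(x_j-x_j(Q'_J))\in W_0^{1,2}(\Omega)$. Then $\nabla h_j=e_j+\nabla w_j$ in $\mathcal Z$. By \eqref{good}, the bound $|h_j|\lesssim r$, and Caccioppoli's inequality at the boundary,
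\begin{equation}\label{corr}
|w_j|\lesssim\dist(\cdot,E),\qquad\int_{T_s(P)}|\nabla h_j|^2\lesssim s^n\quad(P\in E,\ s>0).
\end{equation}

It suffices to prove that
\begin{equation}\label{goal}
\sum_{I\in\cS}\sigma(I)|\lambda_I(u_f^J)|\lesssim r^d
\end{equation}
for every finite family $\cS\subset\D(J)$ of disjoint cubes meeting $E$. Indeed, the maximal cubes that meet $E$ and have $|\lambda_I(u^J_f)|>m$ then have total measure $\lesssim r^d/m$. So $\mathcal Y_m(f,J)$ contains half of $E$ when $m$ is large.

Fix $\cS$, give each $I$ the sign of $\lambda_I(u_f^J)$, and let $\varepsilon,D,H,v$ be as in Section 2. Regarding $E$ as a subset of $\R^d$, put $\rho(x)=\varepsilon+\dist(x,E)$. Then $D\approx|t|+\rho(x)$.

\emph{Step 2: reduction to a sawtooth region.} Extend $f$ to a $1$-Lipschitz function on $\R^n$. Put $F_0=\varphi_J(f-f(Q_J'))$ and $f_1(x)=F_0(x,0)$. Let $\Phi\in C_c^\infty(\R^d)$ be even with integral $1$, and let $\Phi_t=t^{-d}\Phi(\cdot/t)$. For $t>0$ put
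\[
F_1(x,t)=\Phi_t*f_1(x),\qquad g=\partial_tF_1.
\]
Then $|F_1-F_0|\lesssim t$ and $|\nabla F_1|+t|\nabla^2F_1|\lesssim1$.

Fix a smooth increasing $\vartheta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set
\[
\Psi=\vartheta(t/\rho(x))\big(1-\vartheta(t/r_1)\big),\qquad F=F_0+\Psi(F_1-F_0).
\]
The function $\Psi$ is supported in the compact set $\{\rho(x)\le t\le2r_1\}\subset\mathcal Z$, and $|\nabla\Psi|\lesssim1/t$. So $\Lip F\lesssim1$ and $F=F_0$ on $\dom$. In $\Omega$, the field $\nabla F-\Psi\nabla F_1$ is bounded and vanishes a.e.\ outside
\[
U=\Omega\cap2U_J\cap\{\Psi\ne1\}.
\]

We check the hypothesis of Lemma \ref{pot} for $U$ and $\Sigma=\{t=0\}$. Let $X=(x,t)\in U$, and let $c>0$ be small. If $D(X)\ge cr$, take $P=(x',0)$ with $|x'|=2r_1$. Otherwise $|x|<2r_1$ and $|t|<r_1$, and hence $t<2\rho(x)$. If $|t|\le2\rho(x)$, take $P=(x,0)$. In the remaining case $t<0$ and $D(X)\approx|t|$. Join $X$ to $(x,|t|)\in\mathcal Z$ by a curve as in the definition of a uniform domain. It crosses $\Sigma$ at a point $P$ with $|X-P|\lesssim|t|\lesssim\delta(P)\lesssim D(P)$, as required.

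By \eqref{dual} and Lemma \ref{pot}, the estimate \eqref{goal} reduces to
\begin{equation}\label{goal2}
\Big|\int\Psi A\nabla F_1\cdot\nabla v\Big|\lesssim r^d.
\end{equation}

\emph{Step 3: square function estimates.} Partition $\{t>0\}$ into boxes $W=q\times[\ell_W,2\ell_W)$, where $q\subset\R^d$ is a standard dyadic cube of side $\ell_W$. Write $\widehat W=q\times(0,2\ell_W)$. Let $\W$ consist of the boxes that meet $\{\rho(x)\le t\le2r_1\}$. On such a box $\delta\approx D\approx\ell_W$. So \eqref{good} and (F1) give $G\gtrsim\ell_W\theta(J)$ there. Lemma \ref{pot} and \eqref{corr} now give
\begin{equation}\label{sv}
\sum_{W\in\W}\ell_W\int_W|\nabla v|^2\lesssim r^d,\qquad\int_{\widehat W}|\nabla h_j|^2\lesssim\ell_W^n\quad(W\in\W).
\end{equation}
Let $\W_0\subset\W$ consist of the boxes meeting $\{\rho\le t\le2\rho\}$ or $\{t\ge r_1\}$. Boundedly many meet the second set. For those meeting the first, $\rho\approx\ell_W$ on a fixed fraction of $q$, and these parts have bounded overlap. Hence
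\begin{equation}\label{w0}
\sum_{W\in\W_0}\ell_W^d\lesssim r^d.
\end{equation}
Since $\Phi$ is even, Plancherel's theorem gives, for each $k\ge2$,
\begin{equation}\label{pl}
\int_{t>0}\Big(\frac{g^2}t+t^{2k-3}|\nabla^kF_1|^2\Big)\lesssim\|\nabla f_1\|_2^2\lesssim r^d.
\end{equation}
Put $\gamma_j=\Psi\,\partial_jF_1$, and note that $\nabla\Psi=0$ a.e.\ outside the boxes of $\W_0$. By \eqref{w0}, \eqref{pl} and Sobolev's inequality on each box,
\begin{equation}\label{sg}
\sum_{W\in\W}\ell_W^{n+1}\|\nabla\gamma_j\|_{L^\infty(W)}^2\lesssim r^d.
\end{equation}

\emph{Step 4: inserting the correctors.} The integral in \eqref{goal2} equals
\[
\int\Psi g\,Ae_n\cdot\nabla v+\sum_{j=1}^d\int\gamma_jAe_j\cdot\nabla v.
\]
The first term is $O(r^d)$ by \eqref{sv} and \eqref{pl}. Fix $j$, and write $\gamma=\gamma_j$, $w=w_j$ and $\bb=A\nabla h_j$. Then $Ae_j=\bb-A\nabla w$ in $\mathcal Z$, and $\divt\bb=0$. Using this and \eqref{v},
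\[
\int\gamma Ae_j\cdot\nabla v=-\int v\,\bb\cdot\nabla\gamma-\int H\gamma w+\int wA\nabla\gamma\cdot\nabla v.
\]
Since $|w|\lesssim D$, the second term is $O(r^d)$. So is the third, by \eqref{sv} and \eqref{sg}.

\emph{Step 5: the divergence free field.} It remains to bound $\int v\,\bb\cdot\nabla\gamma$. With integrands evaluated at $(x,s)$, define
\[
\Pi(x,t)=\int_t^\infty v\,\partial_t\gamma\,ds,\qquad
\mathbf R(x,t)=\int_t^\infty(\partial_t\gamma\,\nabla_xv-\partial_tv\,\nabla_x\gamma)\,ds.
\]
Then $\nabla\Pi+v\nabla\gamma=(\mathbf R,0)$. For smooth $v$ and $\gamma$ this is an integration by parts in $s$. The general case follows by mollification, since $\gamma$ is Lipschitz with compact support in $\mathcal Z$.

For $t\le\rho(x)$ we have $\Pi(x,t)=\Pi_0(x):=\Pi(x,0)$, which vanishes unless $\rho(x)\le2r_1$. Let $\zeta=\vartheta(2t/\rho(x))$. This function equals $1$ on the support of $\gamma$, and $\zeta\Pi\in W^{1,2}$ has compact support in $\mathcal Z$. Testing $\divt\bb=0$ with $\zeta\Pi$ gives
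\begin{equation}\label{flux}
\int v\,\bb\cdot\nabla\gamma=\int\zeta\,\bb\cdot(\mathbf R,0)+\int\Pi_0\,\bb\cdot\nabla\zeta .
\end{equation}
By Fubini's theorem, \eqref{sv} and \eqref{sg}, the first term on the right is at most a constant times
\begin{multline*}
\iint|\nabla\gamma(x,s)||\nabla v(x,s)|\Big(\int_0^s|\bb(x,t)|\,dt\Big)dx\,ds\\
\lesssim\sum_{W\in\W}\|\nabla\gamma\|_{L^\infty(W)}\|\nabla v\|_{L^2(W)}\,\ell_W^{(n+2)/2}\lesssim r^d.
\end{multline*}
Next, $|\nabla\zeta|\lesssim\rho^{-1}\chi_{\{0<t\le\rho\}}$. So \eqref{sv} and \eqref{w0} give
\[
\int_{\{\rho\le2r_1\}}\Big(\int|\bb\cdot\nabla\zeta|\,dt\Big)^2dx\lesssim\sum_{W\in\W_0}\ell_W^{-1}\int_{\widehat W}|\bb|^2\lesssim r^d.
\]
The second term in \eqref{flux} is therefore $O(r^d)$ once we show that $\|\Pi_0\|_2\lesssim r^{d/2}$.

Put $V=v\Psi$. Then $|V|\lesssim1$, and $\int t|\nabla V|^2\lesssim r^d$ by \eqref{sv} and \eqref{w0}. We have
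\[
\Pi_0=\int_0^\infty v\,\partial_jF_1\,\partial_t\Psi\,dt+\int_0^\infty V\partial_jg\,dt .
\]
The first integral is bounded and vanishes for $|x|>3r_1$. We test the second against $\phi\in C_c^\infty(\R^d)$ with $\|\phi\|_2=1$. Write $\phi=\phi_t+t\divt_x\mathbf q_t$, where
\[
\phi_t=\Phi_t*\phi,\qquad
\widehat{\mathbf q_t}(\xi)=\frac{-i\xi\,(1-\widehat\Phi(t\xi))}{t|\xi|^2}\,\widehat\phi(\xi).
\]
Since $\Phi$ is even, Plancherel's theorem gives $\int(t|\nabla_x\phi_t|^2+|\mathbf q_t|^2/t)\lesssim1$. Also, $g$ is the convolution of the bounded function $\nabla f_1$ with a dilate of the mean zero kernel $-x\Phi(x)$. So $g^2\,dx\,dt/t$ is a Carleson measure, and $\int\phi_t^2g^2/t\lesssim1$ by Carleson's inequality. Integrating by parts in $x$,
\[
\int\phi V\partial_jg=-\int g\,(V\partial_j\phi_t+\phi_t\partial_jV)-\int t\,\mathbf q_t\cdot(\partial_jg\,\nabla_xV+V\nabla_x\partial_jg).
\]
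Each of the four terms is $O(r^{d/2})$. This follows from the Cauchy--Schwarz inequality, the bounds just stated, \eqref{pl} with $k=3$, and $t|\nabla g|\lesssim1$. Hence $\|\Pi_0\|_2\lesssim r^{d/2}$, and \eqref{goal2} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The conditions are necessary by Theorem \ref{A}, since $(R)_0$ contains $(T)$. Conversely, Theorem \ref{T1} gives $(B)$ with $f_0=0$ and $\tau=1$, and Theorem \ref{Rp} applies.
\end{proof}

If the coordinate functions solve $Lh=0$, then $(T)$ holds trivially. This gives the following result, in which $A$ need have no smoothness. For the Laplacian it is contained in \cite{MT}.

\begin{corollary}
Let $\Omega$ be chord-arc, and suppose that $\sum_i\partial_ia_{ij}=0$ in the sense of distributions for each $j$. Then $(R)_p$ and $(D^*)_{p'}$ are equivalent for all $1<p<\infty$.
\end{corollary}

\subsection{$(D^*)_{p'}$ does not imply $(R)_p$}

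\begin{proof}[Proof of Theorem \ref{C}]
Fix $\phi\in C^\infty([0,\infty))$ with $\phi(s)=\sinh s$ for $s\le1$ and $\phi(s)=0$ for $s\ge2$. Put $\varepsilon_k=\varepsilon\mu(2^{-k})$, where $\varepsilon>0$ is small. Then $\sum\varepsilon_k^2=\infty$. For $x\in\R$ and $t\ge0$ define
\[
U(x,t)=x+\sum_{k\ge1}\varepsilon_k2^{-k}\phi(2^kt)\cos(2^kx).
\]
This function is continuous, smooth for $t>0$, and satisfies $U(x,0)=x$. For $t>0$ we have
\[
U_x=1-\sum_{k\ge1}\varepsilon_k\phi(2^kt)\sin(2^kx),\qquad|U_x-1|+t|\nabla U_x|\lesssim\varepsilon .
\]
Define $a_0$ by
\[
a_0U_x=1-\sum_{k\ge1}\varepsilon_k\phi''(2^kt)\sin(2^kx).
\]
Differentiating in $x$ gives $(a_0U_x)_x+U_{tt}=0$. Moreover,
\[
a_0-1=\frac1{U_x}\sum_{k\ge1}\varepsilon_k(\phi-\phi'')(2^kt)\sin(2^kx),
\]
and only a term with $1<2^kt<2$ can be nonzero. So $|a_0-1|+t|\nabla a_0|\lesssim\varepsilon\mu(t)$.

Write $t=X_n$. Let $\Omega\subset\{t>0\}$ be a bounded smooth domain which coincides with the half-space in $B_3(0)$. Let $\chi\in C_c^\infty(B_2(0))$ equal $1$ on $B_1(0)$, and set
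\[
A=\operatorname{diag}(a,1,\dots,1),\qquad a=1+\chi\cdot\big(a_0(X_1,t)-1\big).
\]
Again $|a-1|+t|\nabla a|\lesssim\varepsilon\mu(t)$. Let $|X-Y|=s$. Use the gradient bound if both points have height at least $s$, and the bound on $a-1$ otherwise. By concavity, $|a(X)-a(Y)|\lesssim\varepsilon\mu(s)$. For small $\varepsilon$, the matrix $A$ is therefore elliptic and has modulus of continuity $\mu$.

The function $t$ solves $Lt=0$. So $G\approx t$ near $\Delta_{5/2}(0)$ by the comparison principle. Near the rest of the boundary $L$ is the Laplacian, and $G\approx\delta$ by boundary regularity and Hopf's lemma. By (F1), $\theta(I)\approx1$ for all cubes, that is, $d\omega/d\sigma\approx1$.

Suppose that $X_1$ is admissible, and let $h$ be the corresponding solution in $T_1(0)$. If $N_{1/4}(\nabla h)(P)<\infty$, then $h(P+te_n)-h(P)=O(t)$ as $t\to0$, by the interior estimates and telescoping. The function $h-U(X_1,t)$ is a bounded solution in $T_1(0)$ vanishing on $\Delta_1(0)$. By the comparison principle it is $O(t)$ in $T_{3/4}(0)$. Hence $U(x,t)-x=O(t)$ for all $x$ in a set of positive measure. But
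\[
\frac{U(x,2^{-j})-x}{2^{-j}}=\sum_{k\le j}\varepsilon_k\frac{\sinh2^{k-j}}{2^{k-j}}\cos(2^kx)=\sum_{k\le j}\varepsilon_k\cos(2^kx)+O(1).
\]
Since $\sum\varepsilon_k^2=\infty$, the partial sums of this lacunary series are unbounded almost everywhere \cite[Chapter V, \S6]{Zyg}. This is a contradiction. So $(T)$ and $(R)_0$ fail, and by Lemma \ref{adm} so does $(R)_q$ for every $q>0$.
\end{proof}

The same argument shows that $N(\nabla u_{X_1})=\infty$ almost everywhere on $\Delta_{1/2}(0)$, although the boundary datum is linear. In particular, the question at the end of \cite{DK} is settled.

\begin{corollary}
On a chord-arc domain, suppose that $\omega\in A_\infty$. If $(T)$ holds, then so does $(R)_1$, and $(R)_p$ is equivalent to $(D^*)_{p'}$ for all $1<p<\infty$. If $(T)$ fails, then $(R)_q$ fails for all $q\ge0$. Both cases occur for symmetric operators on a smooth domain.
\end{corollary}

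\begin{thebibliography}{AHMNT}

\bibitem[AHMT]{AHMT} M. Akman, S. Hofmann, J. M. Martell, T. Toro, \emph{Perturbation of elliptic operators in 1-sided NTA domains satisfying the capacity density condition}, Forum Math. 35 (2023).

\bibitem[AL]{AL} M. Avellaneda, F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).

\bibitem[AHMNT]{AHMNT} J. Azzam, S. Hofmann, J. M. Martell, K. Nystr\"om, T. Toro, \emph{A new characterization of chord-arc domains}, J. Eur. Math. Soc. 19 (2017).

\bibitem[BD]{BD} N. Badr, G. Dafni, \emph{An atomic decomposition of the Haj\l asz Sobolev space $M^1_1$ on manifolds}, J. Funct. Anal. 259 (2010).

\bibitem[BJ]{BJ} C. Bishop, P. Jones, \emph{Harmonic measure and arclength}, Ann. of Math. 132 (1990).

\bibitem[CFMS]{CFMS} L. Caffarelli, E. Fabes, S. Mortola, S. Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981).

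\bibitem[Chr]{Chr} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. 60/61 (1990).

\bibitem[CF]{CF} R. Coifman, C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974).

\bibitem[DFM]{DFM} G. David, J. Feneuil, S. Mayboroda, \emph{Elliptic theory in domains with boundaries of mixed dimension}, arXiv:2003.09037.

\bibitem[DJ]{DJ} G. David, D. Jerison, \emph{Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals}, Indiana Univ. Math. J. 39 (1990).

\bibitem[DJo]{DJo} G. David, J.-L. Journ\'e, \emph{A boundedness criterion for generalized Calder\'on--Zygmund operators}, Ann. of Math. 120 (1984).

\bibitem[DM]{DM} G. David, S. Mayboroda, \emph{Good elliptic operators on Cantor sets}, Adv. Math. 383 (2021).

\bibitem[Din]{Din} M. Dindo\v s, \emph{The Regularity datum on time-varying graph domains and Dirichlet--Regularity duality}, arXiv:2609.18874.

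\bibitem[DHP]{DHP} M. Dindo\v s, S. Hofmann, J. Pipher, \emph{Regularity and Neumann problems for operators with real coefficients satisfying Carleson conditions}, J. Funct. Anal. 285 (2023).

\bibitem[DK]{DK} M. Dindo\v s, J. Kirsch, \emph{The regularity problem for elliptic operators with boundary data in Hardy--Sobolev space $HS^1$}, Math. Res. Lett. 19 (2012); arXiv:1110.5189.

\bibitem[DPR]{DPR} M. Dindo\v s, J. Pipher, D. Rule, \emph{Boundary value problems for second-order elliptic operators satisfying a Carleson condition}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[Gal]{Gal} J. M. Gallegos, \emph{One-sided Rellich inequalities, Regularity problem and uniform rectifiability}, arXiv:2506.03431.

\bibitem[GMT]{GMT} J. M. Gallegos, M. Mourgoglou, X. Tolsa, \emph{Extrapolation of solvability of the regularity and the Poisson regularity problems in rough domains}, arXiv:2306.06185.

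\bibitem[HKMP]{HKMP} S. Hofmann, C. Kenig, S. Mayboroda, J. Pipher, \emph{The regularity problem for second order elliptic operators with complex-valued bounded measurable coefficients}, Math. Ann. 361 (2015).

\bibitem[HK]{HK} T. Hyt\"onen, A. Kairema, \emph{Systems of dyadic cubes in a doubling metric space}, Colloq. Math. 126 (2012).

\bibitem[Ken]{Ken} C. Kenig, \emph{Harmonic analysis techniques for second order elliptic boundary value problems}, CBMS 83, Amer. Math. Soc., 1994.

\bibitem[KP]{KP} C. Kenig, J. Pipher, \emph{The Neumann problem for elliptic equations with non-smooth coefficients}, Invent. Math. 113 (1993).

\bibitem[Mer]{Mer} A. Merlo, \emph{On the WALA conjecture, Alberti representations and applications}, arXiv:2605.29804.

\bibitem[MPT]{MPT} M. Mourgoglou, B. Poggi, X. Tolsa, \emph{Solvability of the Poisson--Dirichlet problem with interior data in $L^{p'}$-Carleson spaces and its applications to the $L^p$-regularity problem}, arXiv:2207.10554.

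\bibitem[MT]{MT} M. Mourgoglou, X. Tolsa, \emph{The regularity problem for the Laplace equation in rough domains}, Duke Math. J. 173 (2024).

\bibitem[She]{She} Z. Shen, \emph{A relationship between the Dirichlet and regularity problems for elliptic equations}, Math. Res. Lett. 14 (2007).

\bibitem[Ste]{Ste} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961).

\bibitem[Str]{Str} J.-O. Str\"omberg, \emph{Bounded mean oscillation with Orlicz norms and duality of Hardy spaces}, Indiana Univ. Math. J. 28 (1979).

\bibitem[Zyg]{Zyg} A. Zygmund, \emph{Trigonometric series}, Vol. I, Cambridge Univ. Press, 1959.

\end{thebibliography}

\end{document}
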